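\documentclass[11pt]{amsart}
\usepackage{geometry,parskip,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\st}{\operatorname{st}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Complex and symplectic isotopy of curves in $D^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two complex curves in the round $4$-disk are isotopic through complex curves whenever they are isotopic through symplectic surfaces with transverse boundary. The isotopy classes correspond to factorizations of braids into positive half-twists, up to Hurwitz moves, conjugation and positive stabilization. The appendix contains the only step that uses pseudoholomorphic curves.
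\end{abstract}

\maketitle

\section{Introduction}

We compare two kinds of isotopy in the round disk $D^4=\{|z|^2+|w|^2\le1\}\subset\C^2$. A \emph{symplectic surface} is a compact, properly embedded, possibly disconnected surface on which $\omega_{st}$ is positive, which meets $S^3$ transversely, and whose boundary is positively transverse to $\xi_{st}$. A \emph{complex curve} is a set $\{F=0\}\cap D^4$, where $F$ is holomorphic near $D^4$, $dF\neq0$ on this set, and $\{F=0\}$ is transverse to $S^3$. Every complex curve is a symplectic surface. A \emph{symplectic isotopy} is an isotopy through symplectic surfaces. A \emph{complex isotopy} is a family of complex curves defined by a continuous family $F_t$ on a fixed neighborhood of $D^4$. In both cases the boundary may move.

One transverse link can bound several non-isotopic symplectic surfaces \cite{Au,BV}. Oba \cite{Ob} showed that their complements may have isomorphic fundamental groups, and Hayden \cite{Ha2} found examples that are even topologically isotopic. Such examples are described by braid factorizations, which Rudolph \cite{Ru} realized by complex curves. Conversely, Boileau and Orevkov \cite{BO} showed that every symplectic surface comes from a factorization, up to diffeomorphism. Recently Li, Li and Sun \cite{LLS} classified symplectic surfaces with a fixed boundary by Hurwitz orbits, and proved that every symplectic surface is symplectically isotopic to a complex curve in the round disk.

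This leaves the question of whether that complex curve is unique up to complex isotopy. For smooth curves in $\C P^2$ the question does not arise, because singular curves have real codimension two. In $D^4$, tangency to the sphere has real codimension one and cuts the space of equations into chambers. We show that symplectic topology distinguishes all of these chambers.

\begin{theorem}\label{main}
Two complex curves in $D^4$ are complex isotopic if and only if they are symplectically isotopic. Moreover, any symplectic isotopy between them can be replaced by a complex isotopy whose path of boundaries is homotopic to the given one, as a path of transverse links with fixed ends.
\end{theorem}

The chambers can also be listed algebraically. A \emph{factorization} is a tuple $(h_1,\dots,h_k)$ of positive half-twists in a braid group $B_n$, where $k,n\ge0$. \emph{Stable equivalence} is generated by the Hurwitz moves $(h_i,h_{i+1})\mapsto(h_ih_{i+1}h_i^{-1},h_i)$, by simultaneous conjugation, and, for $n\geq1$, by passing to $(h_1,\dots,h_k,\sigma_n)$ in $B_{n+1}$.

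\begin{theorem}\label{markov}
Rudolph's construction induces bijections
\[
\frac{\{\text{factorizations}\}}{\text{stable equivalence}}\longrightarrow
\frac{\{\text{complex curves}\}}{\text{complex isotopy}}\longrightarrow
\frac{\{\text{symplectic surfaces}\}}{\text{symplectic isotopy}}.
\]
\end{theorem}

The main step is to deform an arbitrary complex curve, through complex curves, into a braided one. As in Hayden's proof of quasipositivity \cite{Ha1}, we use induction over the critical points of the radius and stabilize braids along the way. The difficulty is to stay holomorphic inside the fixed round disk. We do so by adjoining an auxiliary disk that meets the curve only on $S^3$ and smoothing the resulting nodes. This realizes both band attachment and Markov stabilization.

Surjectivity of the second map in Theorem~\ref{markov} is the result of \cite{LLS} mentioned above. Theorem~\ref{main} does not depend on that paper. Combining the two gives the following consequence.

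\begin{corollary}\label{cor}
A complex curve in $D^4$ whose boundary is transversely isotopic to the link of a reduced plane curve germ is complex isotopic to the Milnor fiber of that germ. In particular, every complex curve bounded by an unknot is complex isotopic to a linear disk.
\end{corollary}

\section{Braided surfaces}

\subsection{Closed braids and stabilizations}

Put $\theta=\arg z$ and $\phi=\arg w$, so that $\xi_{st}=\ker\alpha$ with $\alpha=|z|^2d\theta+|w|^2d\phi$. The \emph{axis} is $A=\{z=0\}\cap S^3$, and the \emph{pages} are the levels of $\theta$. A path of links always means a transverse isotopy. Paths are composed from left to right, and their homotopies fix the ends.

A point of a transverse link is \emph{good} if it is not on $A$ and $\theta'>0$ there. A \emph{closed braid} is a transverse link all of whose points are good, and a \emph{braid isotopy} is a path of closed braids. For two paths from the same link to closed braids, we write $\gamma\approx\gamma'$ if $\gamma^{-1}\gamma'$ is homotopic to a braid isotopy.

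Let $\Conf_n$ be the space of $n$-point subsets of $\C$. It has $\pi_1=B_n$ and $\pi_2=0$. Recording $w$ in each page turns a closed $n$-braid $K$ into a loop $K(\theta)$ in $\Conf_n$. A smooth loop arises in this way exactly when
\[
|w|<1,\qquad 1-|w|^2+\Im(\bar w\,dw/d\theta)>0 .
\]
\emph{Scaling} $w\mapsto\tau w$, with $0<\tau\le1$, preserves these conditions, and for small $\tau$ it achieves them on any compact family. We therefore treat all smooth loops as closed braids, scaling when necessary.

Similarly, an arc with $\phi'>0$ is a graph $z=z(\phi)$, and it is transverse exactly when $1-|z|^2+\Im(\bar z\,dz/d\phi)>0$. This persists if $z$ is multiplied by any function of $\phi$ with values in $[0,1]$. So a compact family of such arcs which agree near their ends can be contracted to one arc, by moving points straight toward $A$. We call this \emph{radial contraction}.

\begin{definition}
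The set $N_b=\{\Re w\ge b\}\subset S^3$, where $0<b<1$, is a \emph{cap} of a transverse link $K$ if:
\begin{enumerate}
\item $K\cap N_b$ is a single arc, transverse to $\del N_b$, on which $\phi'>0$;
\item all points of $K$ outside the interior of $N_b$ are good.
\end{enumerate}
If $K$ is a closed $n$-braid, a \emph{stabilization} of $K$ is a path to a closed $(n+1)$-braid which moves only this arc, through arcs as in (1).
\end{definition}

\begin{lemma}\label{recognize}
A stabilization exists at every cap of a closed braid. Let $K_t$ be a path from a closed $n$-braid to a closed $(n+1)$-braid, with continuously varying caps $N_{b(t)}$, such that
\begin{equation}\label{winding}
\int_{K_t\setminus N_{b(t)}}d\theta<2\pi(n+1).
\end{equation}
Then this path and any stabilization of $K_0$ at $N_{b(0)}$ are related by $\approx$.
\end{lemma}

\begin{proof}
Consider the replacements for $K_t\cap N_{b(t)}$ which produce a closed $(n+1)$-braid. In the coordinates $(|z|,\theta)$ they form a convex set, and it is nonempty precisely when \eqref{winding} holds. Choose one continuously in $t$, equal to the given arc at $t=1$. Radial contraction connects it to the given arc, uniquely up to homotopy and continuously in $t$.
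\end{proof}

Call a closed braid $K$ \emph{marked} if $K(0)$ has a unique rightmost point. Call it \emph{peaked} if, in addition, $\phi'>0$ at this point and $\Re w|_K$ has its unique global maximum there, positive and nondegenerate. A peaked braid has the cap $N_b$ for $b$ slightly below the maximum. Every closed braid with a cap deforms, together with the cap, to this position: change $|z|$ on the arc so that $\Re w$ has a single, nondegenerate critical point, raise $b$, and rotate $z$.

A marked braid becomes peaked when we gradually add $(i-v)\sin\theta+M\cos\theta$ to all points of $K(\theta)$. Here $v$ is the velocity of the rightmost point of $K(0)$, and $M\gg0$. This works for compact families and keeps peaked braids peaked. Following it by a stabilization defines a path $\st(K)$, unique up to $\approx$. By Lemma~\ref{recognize},
\begin{equation}\label{natural}
\gamma\cdot\st(K')\approx\st(K)
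\end{equation}
for every path $\gamma$ of marked braids from $K$ to $K'$. Up to $\approx$, every stabilization is a braid isotopy followed by some $\st(K)$.

\begin{theorem}[Orevkov--Shevchishin \cite{OS}]\label{OS}
Every path between closed braids is homotopic to a product of braid isotopies, stabilizations and inverses of stabilizations.
\end{theorem}

The theorem stated in \cite{OS} mentions only the ends of the path, but its proof deforms the given path. We explain how it yields the version above.

In the coordinates $(\zeta,\phi)$ with $\zeta=z/|w|$, the set $\{\Re w>0\}$ is the slab $|\phi|<\pi/2$ in $(\R^3,d\phi+|\zeta|^2d\theta)$, the model used in \cite{OS}. Scaling and translation move the two braids into the slab. A generic path between them misses $(0,-1)$. The hyperbolic automorphisms of $D^4$ attracting to $(0,1)$ and repelling from $(0,-1)$ map the slab into itself, so they homotope the whole path into it.

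The proof in \cite{OS} transforms this path into one consisting of closed braids except at finitely many times. At each of these, up to rotation and reversal of time, one strand crosses $A$ in the model
\[
\zeta=(t-3s^2)+i(st-s^3),\qquad \phi=\phi_0+s .
\]
Apart from generic perturbations, the transformation consists of the deformations in \cite[Lemmas 2, 3, 4 and 6]{OS}. They preserve $\phi$, and each is a homotopy of paths. Indeed, those in Lemmas 4 and 6 are $C^0$-small changes of $\theta$ on arcs with $\phi'>0$, where linear interpolation applies. Those in Lemmas 2 and 3 move an arc with $\phi'>0$ in a neighborhood of the segments joining it to $A$. This neighborhood contains no other part of the link, so radial contraction applies. Finally, after rotating $w$ so that $\phi_0=0$, each crossing of $A$, or its reverse, satisfies Lemma~\ref{recognize} with $b$ close to $1$.

\subsection{Legendrian chords}

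\begin{definition}
A \emph{chord} of a transverse link $K$ is an embedded Legendrian arc which meets $K$ exactly in its two ends. It is \emph{standard} if it lies in a page and $w$ is real on it.
\end{definition}

By contact isotopy extension, a path from $K$ to $K'$ carries a chord of $K$ to a chord of $K'$. The isotopy class of the result depends only on the homotopy class of the path. Scaling and real translations of $w$ preserve standard chords.

\begin{lemma}\label{alexander}
For every chord $a$ of a transverse link $K$, some path from $K$ to a closed braid carries $a$ to a standard chord.
\end{lemma}

\begin{proof}
We follow Bennequin's braiding procedure \cite{Be}. After a contact isotopy, $\theta$ and $\phi$ are constant on $a$. Perturb $K$ so that it misses $\{zw=0\}$ and its projection to the $(\theta,\phi)$-torus has only transverse double points, with $\phi'\ne0$ on both branches. One double point is the image of $a$. Note that $\phi'>0$ at every point which is not good.

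At each double point $(\theta_0,\phi_0)$, add $f(\phi-\phi_0)$ to $\theta$ on the branches with $\phi'>0$. Here $f$ is small with small support, $tf(t)\ge0$, $f'(0)$ is large, and $f'\ge-\eta$ for a small $\eta>0$. This fixes the double point and makes both branches good there.

New double points can arise only if exactly one branch is changed and its original slope $d\theta/d\phi$ is the smaller one. Transversality gives $d\theta/d\phi>-|w/z|^2$ on that branch and $d\theta/d\phi<-|w/z|^2$ on the other, which is good. Hence the changed branch is nearer to $A$. So at every double point the branch farther from $A$ is now good.

The points which are not good therefore have a compact neighborhood $V\subset K$, with $\phi'>0$, whose radial segments to $A$ meet no other point of $K\cup a$. By compactness, decreasing $|z|$ arbitrarily on $V$ and changing $\theta$ there by a uniformly small amount creates no intersections. Choose such a change of $\theta$ making it increasing except on finitely many short arcs with disjoint $\phi$-intervals. This is a transverse isotopy if we first decrease $|z|$ sufficiently.

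Move each short arc closer to $A$ than everything else with the same values of $\phi$. By radial contraction we can then replace it by a good arc along which the change of $\theta$ is larger by $2\pi$. We obtain a closed braid, and $a$ has not moved. Finally rotate $w$.
\end{proof}

Call a product of braid isotopies and stabilizations a \emph{positive path}.

\begin{lemma}\label{common}
\begin{enumerate}
\item Every path between closed braids is homotopic to $\eta_0\eta_1^{-1}$ for some positive paths $\eta_0,\eta_1$.
\item Let $\eta$ be a positive path starting at a closed braid with a standard chord. Then some $\eta'\approx\eta$ carries this chord to a standard chord.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_t$ be a braid isotopy with $K_1$ marked. Choose $\chi\colon S^1\to[0,1]$ equal to $1$ near $0$ and to $0$ near $\pi$, and put $K_*(\theta)=K_{\chi(\theta)}(\theta)$. The isotopy is homotopic to $K_{t\chi}$ followed by $K_{\chi+t(1-\chi)}$. The first part is stationary in the page $\pi$ and the second in the page $0$. By \eqref{natural}, we may stabilize $K_*$ instead of $K_1$.

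For (2), rotate the chord into the page $\pi$. It stays standard on the way to $K_*$ and while $K_*$ is made peaked. The cap at the peak misses it. Induction on the number of stabilizations proves (2).

For (1), let $\iota(z,w)=(-z,-w)$, which is joined to the identity by rotations. Consider two paths from the same braid, each a braid isotopy followed by one stabilization. We may perform one stabilization as $\iota\st(\iota K_0)$ and the other as $\st(K_1)$, where $\iota K_0$ and $K_1$ are marked and $K_0,K_1$ are joined by a braid isotopy. Then $K_*$ and $\iota K_*$ are both marked. Adding $g(\theta)+M\cos\theta$, for suitable $g'(0)$ and $g'(\pi)$ and large $M$, makes both peaked. The two stabilizations now have disjoint supports, so they commute. Thus an inverse stabilization can be moved past a stabilization, and (1) follows from Theorem~\ref{OS}.
\end{proof}

\subsection{Braided complex curves and their descriptions}

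Let $\D\subset\C$ be the closed unit disk. Let $\mathcal P_n$ consist of the monic polynomials $P(z,w)$ of degree $n$ in $w$, with coefficients holomorphic near $\D$, whose discriminant has only simple zeros in $\D$ and none on $\del\D$. The zero set of $P$ over $\D$ is a nonsingular braided surface. Write $P(z)$ for the set of roots over $z$. The braid monodromies along a geometric basis of loops around the branch points form a factorization in $\pi_1(\Conf_n,P(1))$. Changes of geometric basis produce exactly its Hurwitz orbit.

\begin{definition}
We call $P$, and the set $C_P=\{P=0\}\cap D^4$, \emph{thin} if
\begin{equation}\label{thin}
|w\,\del_zP|<|z\,\del_wP|
\end{equation}
at all zeros of $P$ with $|z|^2\le1\le|z|^2+|w|^2$.
\end{definition}

On a branch $w(z)$, condition \eqref{thin} reads $|ww'|<|z|$. It implies that $|z|^2+|w|^2$ increases in the radial direction of the $z$-plane. Hence $C_P$ is a complex curve bounded by a closed braid. Scaling the roots by $\tau$ preserves thinness, and for small $\tau$ achieves it on any compact family in $\mathcal P_n$. As $\tau\to0$, the boundary braid multiplied by $1/\tau$ converges to the loop $P(e^{i\theta})$. We identify the two loops by this deformation.

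\begin{definition}
A \emph{filling} of a transverse link $K$ is a complex curve $C$ together with a path $\gamma$ from $\del C$ to $K$. We identify $(C,\gamma)$ with $(C',\gamma')$ if some complex isotopy from $C$ to $C'$ has boundary path homotopic to $\gamma\gamma'^{-1}$. A filling is \emph{braided} if it is represented by a thin curve and a braid isotopy.
\end{definition}

A path from $K$ to $K'$ transports fillings bijectively. A braided representative gives a Hurwitz orbit of factorizations of the braid $[K]\in\pi_1(\Conf_n,K(0))$. The following is a one-parameter version of Rudolph's construction \cite{Ru}.

\begin{proposition}\label{rudolph}
Every factorization of $[K]$ comes from a braided filling. Before scaling, we may take $P(1)=K(0)$ and the braid isotopy stationary in the page $0$. Braided representatives with the same Hurwitz orbit define the same filling.
\end{proposition}

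\begin{proof}
A braid isotopy from $P(e^{i\theta})$ to $K$ gives a path $\ell$ from $P(1)$ to $K(0)$. Every $\ell$ which identifies the two braids arises in this way. Since $\pi_2(\Conf_n)=0$, it determines the isotopy up to homotopy. So it suffices to classify the pairs $(P,\ell)$ up to deformation.

Call a smooth path $q\colon[0,1]\to\C^n$ of monic polynomials a \emph{spine} if its discriminant has only simple zeros, none at the ends. A real-analytic spine extends without new zeros to a thin ellipse with major axis $[0,1]$. Composing with a Riemann map that fixes $1$ gives $P_q\in\mathcal P_n$. Paths along the upper side of the interval give it a geometric basis.

Conversely, given $P$ and a geometric basis, choose a real-analytic arc through all branch points which ends at $1$ and induces this basis. Shrink $\D$ to a thin neighborhood of the arc and compose $P$ with the Riemann maps. This deforms $P$ to some $P_q$. Moreover, compact families of smooth spines can be $C^1$-approximated by polynomial spines with the same values at the ends and at the zeros. It remains to classify pairs $(q,\ell)$ with $q$ a smooth spine.

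At a simple zero two roots collide, to leading order as $w_0\pm\sqrt{c(t-t_0)}$ with $c\ne0$. Such a collision, together with a homotopy class of paths from a nearby configuration to $K(0)$, determines an arc joining two points of $K(0)$. Every arc occurs. Two such data with isotopic arcs deform to one another, since the corresponding isotopy of the plane can be chosen to keep the arc short and straight. Thus their deformation classes are the half-twists.

A pair $(q,\ell)$ consists of $k$ such data and of connecting paths, whose homotopy classes the data determine. Hence these pairs are classified by $k$-tuples of half-twists. Finally, $\ell$ can be absorbed into $q$.
\end{proof}

\section{Proof of Results}

We use the coordinates
\[
x=\frac{1-z}{1+z},\qquad y=\frac{w}{1+z},
\]
centered at the point $p$ with $(z,w)=(1,0)$. They identify $D^4\setminus\{-p\}$ with $\{\Re x\ge|y|^2\}$, and $|z|\le1$ becomes $\Re x\ge0$. Give $x$ weight $2$ and $y$ weight $1$, and write $O(m)$ for terms of weight at least $m$.

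\emph{Rescaling by $\lambda$} means substituting $(\lambda^2x,\lambda y)$ for $(x,y)$, as in Pinchuk's scaling method. It preserves both inequalities. As $\lambda\to0$, a holomorphic function divided by the appropriate power of $\lambda$ converges locally uniformly to its part of lowest weight. Also $w/\lambda\to2y$ and $\theta/\lambda^2\to-2\Im x$.

\subsection{Nodes on the sphere}

Let $H$ be holomorphic near $o\in S^3$, with $H(o)=0$ and $dH(o)=0$. Suppose that its quadratic part $Q$ is nondegenerate and that $Q|_{\xi_o}\neq0$. In other words, $\{H=0\}$ has a node whose branches are transverse to $S^3$. The $Q$-orthogonal complement of $\xi_o$ meets $T_oS^3$ in a real line $\R v$, and $Q(v)\ne0$.

\begin{lemma}\label{node}
Assume that $Q(v)$ is not a positive real number. Let $H_\nu\to H$ have nodes $o_\nu\to o$ on $S^3$. Let $q_\nu\to o$ satisfy $H_\nu(q_\nu)>0$. Then $dH_\nu(q_\nu)\ne0$ for large $\nu$. If the directions of $q_\nu-o_\nu$ approach $T_oS^3$, as they do when $q_\nu\in S^3$, then $\ker dH_\nu(q_\nu)$ stays bounded away from $\xi_o$.
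\end{lemma}

\begin{proof}
Put $r_\nu=|q_\nu-o_\nu|$ and pass to a subsequence with $(q_\nu-o_\nu)/r_\nu\to u$. Then
\[
H_\nu(q_\nu)/r_\nu^2\to Q(u)\ge0,\qquad dH_\nu(q_\nu)/r_\nu\to2Q(u,\cdot)\ne0 .
\]
If $u\in T_oS^3$ and the last form vanished on $\xi_o$, then $u\in\R v$, and so $Q(v)>0$.
\end{proof}

Suppose that complex curves $C=\{F=0\}$ and $E=\{G=0\}$ meet transversely and only on $S^3$. Choose a holomorphic function $u$ such that $u(o)\notin\R_{\ge0}Q(v)$ at each node $o$ of $FG$. By Lemma~\ref{node}, applied to $FG/u$, the set $\{FG=\e u\}\cap D^4$ is a complex curve for all small $\e>0$, uniformly in compact families. The admissible functions $u$ form a path-connected set. Thus the complex isotopy class of this curve depends only on $C\cup E$. We call it the \emph{resolution} of $C\cup E$. It is constant when $C$ and $E$ vary with the nodes remaining on $S^3$.

Below, some curves are given by parametrizations. A continuous family of nonsingular closed curves in a slightly larger ball has, locally in the parameter, a continuous family of equations near $D^4$, by the solution of the second Cousin problem. Two equations for one curve differ by a factor $e^h$. So such a family, if transverse to $S^3$, is a complex isotopy.

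\subsection{Attaching a band}

\begin{definition}
A \emph{saddle} is a function $F$, holomorphic near $D^4$, whose zero set in $D^4$ is nonsingular and transverse to $S^3$ except at $p$, where
\[
F=x-\kappa y^2+O(3),\qquad\kappa>1 .
\]
\end{definition}

For small real $s$, let $F_s=F+g_0(s)+g_1(s)w$ be the function which vanishes at the two points $(x,y)=(s,\pm\sqrt s)$. Solving these two linear equations gives $g_0=(\kappa-1)s+O(s^2)$ and $g_1=O(s)$. If $s$ has weight $2$, then
\[
F_s=x-\kappa y^2+(\kappa-1)s+O(3).
\]
For $s\ne0$ this defines a complex curve $C_s$. For $s>0$, the curve $C_{-s}$ has one more band than $C_s$. We will see that the Legendrian arc
\[
a_s=\{(s\zeta^2,\sqrt s\,\zeta):-1\le\zeta\le1\}
\]
is a chord of $\del C_s$. It is then a standard chord.

\begin{proposition}\label{band}
Let $F,F'$ be saddles and let $s>0$ be small. If a complex isotopy from $C_s$ to $C_s'$ carries $a_s$ to a chord isotopic to $a_s$, then $C_{-s}$ and $C'_{-s}$ are complex isotopic.
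\end{proposition}

\begin{proof}
\emph{Step 1: a disk along a chord.}
Let $C$ be any complex curve. Let $a$ be a chord of $\del C$ with a regular polynomial parametrization $\gamma(\zeta)=(x(\zeta),y(\zeta))$, $-1\le\zeta\le1$. Put $\varrho=|y|^2-\Re x$ and $\zeta=\zeta_1+i\zeta_2$. Since $a$ is Legendrian, $\varrho\circ\gamma$ and its differential vanish on the real axis. Its Laplacian is $4|y'|^2$, which is positive on $[-1,1]$. Hence $\varrho\circ\gamma=\zeta_2^2m(\zeta)$, with $m>0$ on a small rectangle around $[-1,1]$. Set
\[
\gamma_\delta(\zeta)=\bigl(x(\zeta)+\delta(1-\zeta^2),\,y(\zeta)\bigr),
\qquad\text{so that}\qquad
\varrho\circ\gamma_\delta=\zeta_2^2(m-\delta)-\delta(1-\zeta_1^2).
\]
For small $\delta>0$ this function is positive on the boundary of the rectangle. Its $\zeta_2$-derivative vanishes only where $\zeta_2=0$, and its $\zeta_1$-derivative is nonzero at $\zeta=\pm1$. So $\gamma_\delta$ cuts out a complex curve $E_\delta\subset D^4$.

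The equation of $C$, composed with $\gamma$, has simple zeros at $\pm1$ and no other zeros on the rectangle, if the latter is small enough. By Rouch\'e's theorem the same holds for $\gamma_\delta$. Thus $E_\delta$ meets $C$ transversely, and only at the ends of $a$. Let $C\#a$ be the resolution of $C\cup E_\delta$. It is constant along continuous families of curves with polynomial chords of bounded degree.

\emph{Step 2: $C_s\#a_s=C'_s\#a_s$.}
The hypothesis gives a path of curves with smooth chords. After a small rotation of the intermediate pairs, the chords miss $-p$. A Legendrian arc is determined by its initial point and the function $y(\zeta)$, because $x'=2\bar yy'$.

Replace $y$ by its Bernstein polynomial of a fixed high degree. This is a $C^1$-approximation, it keeps $y(\pm1)$, and it does not change the first and last chords. To restore $\Im x(1)$, replace $y$ by $y+ic(1-\zeta^2)y'$ for a small real $c$. The implicit function theorem provides $c$ continuously, since
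\[
\del_c\Im x(1)\big|_{c=0}=-4\int_{-1}^1(1-\zeta^2)|y'|^2\,d\zeta\ne0 .
\]
We obtain a path of polynomial chords, to which Step 1 applies.

\emph{Step 3: $C_s\#a_s$ is the class of $C_{-s}$.}
For the chord $a_s$ and $0<\delta\le s$, the region $\varrho\circ\gamma_\delta\le0$ is an ellipse in the unit disk. Uniformly for $0\le\delta\le s$ and $|\zeta|\le2$,
\[
s^{-1}F_s\circ\gamma_\delta=(\kappa-1+\delta/s)(1-\zeta^2)+o(1)\qquad(s\to0).
\]
So the only zeros are $\pm1$. For $\delta=0$ this shows that $a_s$ is a chord. It also allows us to increase $\delta$ to $s$, where $E_\delta$ is the linear disk $x=s$. This disk has the equation $G_s=(x-s)/(1+x)$, an affine function of $z$ which has no zeros on $D^4$ when $s<0$.

We claim that $\{F_sG_s=\e\}\cap D^4$ is a complex curve for all small $s\in\R$ and $\e>0$. Otherwise there are singular points or tangencies $(x,y)$ with $(s,\e)\to0$, and they must converge to $p$. Rescale by $\lambda=|x|^{1/2}+|y|+|s|^{1/2}+\e^{1/4}$, giving $\e$ weight $4$. In the limit we find a singular point or tangency of
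\begin{equation}\label{model}
\bigl(x-\kappa y^2+(\kappa-1)s\bigr)(x-s)=\e,\qquad \e\ge0,\quad (x,y,s,\e)\ne0 .
\end{equation}

If $\e=0$, then $s>0$ and the point is one of the nodes $(s,\pm\sqrt s)$. By symmetry we may take $s=1$ and the node $(1,1)$. There $Q(X,Y)=(X-2\kappa Y)X$ and $v=i(2\kappa,2-\kappa)$, so $Q(v)=-4\kappa^2(\kappa-1)<0$. Lemma~\ref{node} excludes this case.

If $\e>0$, put $u=x-s=u_1+iu_2$. Then \eqref{model} becomes
\[
\kappa y^2=R(x),\qquad R=u+\kappa s-\e/u .
\]
The zeros of $R$ are real, simple and nonzero in the variable $x$. So the curve is nonsingular, and $y\ne0$ on its boundary. At a tangency we have $\kappa y=R'\bar y$. Writing $\psi=\arg y$, this says
\begin{equation}\label{tangent}
1+\e/u^2=R'=\kappa e^{2i\psi}.
\end{equation}
Since $R=\kappa s+2u-uR'$ and $|y|^2=s+u_1$, we obtain $\kappa s+2u=\kappa e^{2i\psi}(s+u_1+u)$. Multiplying by $e^{-i\psi}$ and taking real parts gives
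\[
2(\kappa-1)u_1\cos\psi=(\kappa+2)u_2\sin\psi .
\]
Hence $u_1u_2\sin2\psi\ge0$. But \eqref{tangent} gives $\kappa\sin2\psi=-2\e u_1u_2/|u|^4$, so $u_1u_2=0$. If $u$ is real, then $\cos\psi=0$ and $R'=-\kappa$, whereas $R'>1$. If $u$ is imaginary, then $\sin\psi=0$ and $R'=\kappa$, whereas $R'<1$. This proves the claim.

For fixed $s>0$ and small $\e$, the sign of $Q(v)$ shows that $\{F_sG_s=\e\}$ represents $C_s\#a_s$. Moving $s$ to $-s$ and then $\e$ to $0$ deforms it to $C_{-s}$. The same holds for $F'$, and Step 2 finishes the proof.
\end{proof}

\subsection{Stabilizing a complex curve}

\begin{proposition}\label{stab}
A positive path transports braided fillings to braided fillings and changes their factorizations by a stable equivalence. Every move $(h_1,\dots,h_k)\mapsto(h_1,\dots,h_k,\sigma_n)$ is realized in this way, up to Hurwitz moves and conjugation.
\end{proposition}

\begin{proof}
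It suffices to treat $\st(K)$ for a marked braid $K$.

\emph{Step 1: the deformation.}
By Proposition~\ref{rudolph}, represent the filling by $P$ with $P(1)=K(0)$. Let $w_0(z)$ be the root which is rightmost at $z=1$. Add an affine function of $z$ to all roots so that $w_0(1)=0$ and $w_0'(1)=\mu$, where $\mu>0$ is large.

On $\del\D$, the parameter $\mu$ contributes $-\mu(1-\cos\theta)$ to $\Re w$. So $\Re w<0$ at all zeros of $P$ over $\del\D$ other than $p$. By the maximum principle this holds over all of $\D$. Scale so that $P$ is thin, keeping the notation $\mu$ for the new slope. The braid isotopy from $\del C_P$ to $K$ runs through marked braids.

Let $F=y+O(2)$ be the appropriate constant multiple of $P$, and put
\[
G=\tfrac12(1-z-cw)+\delta=\frac{x-cy}{1+x}+\delta .
\]
Let $(c,\delta)$ run along straight segments from $(0,1)$ to $(0,0)$ and then to $(3,0)$. For $c>0$, the equation $G=0$ defines a linear disk $E_c$, on which $\Re w>0$ except at $p$. We claim that for small $\e>0$ the sets $\{FG=\e\}\cap D^4$ have the following properties.
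\begin{enumerate}
\item[(a)] They are complex curves.
\item[(b)] For $c=0$, their boundaries are marked closed braids.
\item[(c)] For $\delta=0$, their boundaries have the cap $N_b$ with $b=(c+\e^{1/3})/20$, and \eqref{winding} holds.
\item[(d)] For $c=3$, the curve is thin and has the stabilized factorization.
\end{enumerate}

\emph{Step 2: transversality and good points.}
We show (a), and also that a boundary point is good if $c=0$, or if $\delta=0$ and $\Re w\le b$. Take a sequence of parameters with $\e\to0$, and points $q$ on the corresponding curves. After passing to a subsequence, there are three cases.

(i) Either $q$ stays away from $p$ or $\delta$ stays away from $0$. Near $q$ the curves converge smoothly to $C_P$ or to some $E_c$. All points of $\del C_P$ are good. The circle $\del E_c$ is given by
\begin{equation}\label{circle}
(1+c^2)|w|^2=2c\Re w .
\end{equation}
Where $\Re w\le c/20$, we have $|ww'|^2=|w|^2/c^2\le1/10$ and $|z|^2\ge9/10$. These points are good.

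(ii) We have $q\to p$, and $c$ stays away from $0$. Lemma~\ref{node} applies with
\[
Q=(y+\mu x)(x-cy),\qquad v=i(2c,1-c\mu),\qquad Q(v)=-c(1+c\mu)^2 .
\]
Since $\xi_p$ is tangent to a page, boundary points near $p$ are transverse and good.

(iii) We have $q\to p$ and $(c,\delta)\to0$. Give $c,\delta,\e$ the weights $1,2,3$, and rescale by $|x|^{1/2}+|y|+c+\delta^{1/2}+\e^{1/3}$. The limit is a point of
\[
y(x+\delta-cy)=\e,\qquad(x,y,c,\delta,\e)\ne0 .
\]
If $y=0$, it is either a nonsingular point of the line $y=0$, whose boundary is good, or a node with $c>0$. The node is treated as in (ii), with $\mu=0$. If $y=re^{i\phi}\neq0$, the point lies on the nonsingular graph $x=f(y)=cy+\e/y-\delta$, whose boundary is
\begin{equation}\label{polar}
r^2+\delta=(cr+\e/r)\cos\phi .
\end{equation}
In particular $\cos\phi>0$ there. A boundary point is transverse and good when $\Re x-|y|^2$ has positive derivative with respect to $\Re x$ along the curve, that is, when
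\begin{equation}\label{good}
2\Re\frac{r^2}{yf'}<1,\qquad yf'=cy-\e/y .
\end{equation}
For $c=0$ this holds, because $\Re(yf')<0$.

For $\delta=0$, equation \eqref{polar} reads $(c/r+\e/r^3)\cos\phi=1$. It has one simple root $r(\phi)>0$ for each $|\phi|<\pi/2$, so the curve is transverse to the sphere. It also gives
\[
2\Re y\ge(c+\e^{1/3})\cos^2\phi,\qquad |yf'|\ge r^2|\tan\phi| .
\]
If $2\Re y\le(c+\e^{1/3})/20$, then $|\tan\phi|>2$, and \eqref{good} holds.

This proves (a). For $c=0$, the boundaries are closed $n$-braids whose configurations in the page $0$ converge to that of $\del C_P$. This proves (b).

\emph{Step 3: the cap.}
Let $\delta=0$ and $\e\to0$, and consider the part of the boundary where $\Re w\ge b/2$. If $c$ has a positive limit, this part converges smoothly to an arc of \eqref{circle}.

Suppose that $c\to0$, and put $\lambda=c+\e^{1/3}$. Then this part converges to $p$, and we claim that it stays bounded after rescaling by $\lambda$. Indeed, at a point with $|x|\gg\lambda^2$ we would have $|G|\gg\lambda^2$, because $|y|^2\le|x|$. Hence $|F|\ll\lambda$. But $|F|$ is comparable to $|w-w_0(z)|\ge\Re w\ge\lambda/40$, a contradiction. So the rescaled part converges smoothly to an arc of \eqref{polar} with $c+\e^{1/3}=1$.

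On both limit arcs $\phi'>0$, and $\Re w$ has a single critical point, a nondegenerate maximum above the level $b$. With Step 2, this shows that $N_b$ is a cap. Both ends of the arc in the cap have $\Re z>0$, since on \eqref{circle} they satisfy $|1-z|=c|w|\le3/\sqrt{10}$. Thus the integral in \eqref{winding} is never an odd multiple of $\pi$. It is less than $2\pi n$ at $c=0$, which proves (c).

At $c=\delta=0$, the maximum on the limit arc lies in the page $0$. So a small rotation of $z$ through marked braids makes the braid peaked, and stabilization at this cap represents $\st$.

\emph{Step 4: the last curve.}
For $c=3$, the function $FG-\e$ is a constant multiple of a monic polynomial of degree $n+1$ in $w$. Away from $p$, inequality \eqref{thin} holds because it holds for $C_P$ and $E_3$. Near $p$ it follows from Lemma~\ref{node}, since the points with $0\le\Re x\le|y|^2$ approach $p$ tangentially to $S^3$.

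The discriminant of $FG$ has the old simple zeros and a double zero at $z=1$. The double zero splits into two simple zeros, asymptotic to $x=\pm2\sqrt{c\e}/(1+c\mu)$. Exactly one lies in $\D$. Its monodromy is the half-twist along the segment joining the two rightmost roots. Away from $z=1$ the new root stays to the right of all the others, so the old monodromies are unchanged. For $K(0)=\{1,\dots,n\}$ the new factor is therefore $\sigma_n$. This proves (d).

At $(c,\delta)=(0,1)$, letting $\e\to0$ connects our family to $C_P$ through curves with marked boundary. By \eqref{natural} and Lemma~\ref{recognize}, the boundary path of the whole complex isotopy is $\approx\st(\del C_P)$. Hence the transported filling is braided.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{markov}}

\begin{proposition}\label{braiding}
Every complex curve is complex isotopic to a thin curve.
\end{proposition}

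\begin{proof}
After a small translation, the curve $\{F=0\}$ misses the origin, and $|z|^2+|w|^2$ is a Morse function on it with distinct critical values. Consider the curves $\{F(rz,rw)=0\}\cap D^4$ for $0<r\le1$. They are empty, hence thin, for small $r$. Between critical radii they change by complex isotopy. We show that the conclusion persists across a critical radius.

After a unitary transformation, the equation at that radius has the form $F=x-\kappa y^2+O(3)$ with $\kappa\ge0$ and $\kappa\ne1$. For nearby equations, the critical value of $|z|^2+|w|^2-1$ near $p$ is a real function with nonzero differential. So the nearby complex curves fall into two complex isotopy classes, according to its sign. We may cross from one class to the other along any convenient family.

Suppose that $\kappa<1$. For small $s>0$, the new curve $\{F=s\}$ is the disjoint union of a curve isotopic to the old one and a small disk $x=f_s(y)$. The functions $|y|^2-\Re\bigl((1-t)f_s+ts\bigr)$ are strictly convex near $y=0$, so the disk deforms to the linear disk $x=s$.

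Now deform the old curve to a thin $C_P$ whose roots satisfy $|w|<1/2$. Carry the small linear disk along a path of points in the complement of the boundary link, ending at $(z,w)=(0,1)$. The result is the thin curve $\{(w-c)P=0\}$, with $c$ slightly less than $1$.

Suppose that $\kappa>1$. The old and new curves are $C_s$ and $C_{-s}$, with $s>0$. By induction, some path from $\del C_s$ makes the filling $C_s$ braided. By Lemma~\ref{alexander}, another path leads to a closed braid and makes $a_s$ standard. By Lemma~\ref{common} and Proposition~\ref{stab}, a single path does both. Let $K$ be its end and $a$ the standard chord, which we rotate into the page $0$.

Take a spine for this braided filling which ends at $K(0)$, and prolong it as follows. First translate the configuration so that the midpoint of $a$ is $0$. Then let the ends of $a$ approach each other along $a$ and collide as $\pm\sqrt{1-t}$ at the final time $t=1$. Approximate by a polynomial path as in Proposition~\ref{rudolph}, keeping the $1$-jet at $t=1$. Restrict to a thin ellipse, using a Riemann map which preserves the real axis.

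We obtain a monic $P$ whose discriminant has simple zeros. Exactly one of them, $z=1$, lies on $\del\D$. Up to a constant factor, $P=x-\kappa'y^2+O(3)$ with $\kappa'>0$. The quantity $ww'$ is bounded on all branches near $\del\D$. So after scaling, $\kappa'>1$ and \eqref{thin} holds except at $p$. Thus $P$ is a saddle, up to a constant factor.

The associated polynomials $P_s$ lie in $\mathcal P_n$ for small $s\ne0$, since the last branch point moves to $x\sim-(\kappa'-1)s$. They are also thin. Otherwise, rescaling points at which \eqref{thin} fails would give a limit point with
\[
x=\kappa'y^2-(\kappa'-1)s,\qquad0\le\Re x\le|y|^2,\qquad(x,y,s)\ne0 .
\]
These conditions force $y\ne0$. Then $|ww'/z|$ tends to $2|y\,dy/dx|=1/\kappa'<1$, a contradiction.

For $s>0$ the last branch point lies outside $\D$. Going back along the prolongation identifies the factorization of $P_s$ with the given one, and it moves the real segment $a_s$ to $a$. Extend this motion of the page $0$ to a braid isotopy from $\del C_{P_s}$ to $K$. It carries $a_s$ to $a$, and by Proposition~\ref{rudolph} it defines the given filling. Hence a complex isotopy from $C_s$ to $C_{P_s}$ carries $a_s$ to $a_s$. By Proposition~\ref{band}, $C_{-s}$ is complex isotopic to the thin curve $C_{P_{-s}}$.
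\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A complex isotopy is symplectic. Conversely, let a symplectic isotopy from $C_0$ to $C_1$ have boundary path $\gamma$. By Proposition~\ref{braiding}, we may assume that both curves are thin. By Lemma~\ref{common}, $\gamma$ is homotopic to $\eta_0\eta_1^{-1}$, where the $\eta_i$ are positive paths ending at one closed braid $K$.

By Proposition~\ref{stab}, the fillings $(C_i,\eta_i)$ have braided representatives $(C_{P_i},\gamma_i)$. These are joined by a symplectic isotopy whose boundary path is homotopic to $\gamma_0\gamma_1^{-1}$. By Proposition~\ref{invariance} in the appendix, they have the same Hurwitz orbit. By Proposition~\ref{rudolph}, the two fillings coincide. This is the assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{markov}]
Conjugating a factorization changes only the path $\ell$ in Proposition~\ref{rudolph}. So the first map is well defined by Propositions~\ref{rudolph} and~\ref{stab}. It is surjective by Proposition~\ref{braiding}.

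In the preceding proof, the factorization of $P_i$ is stably equivalent to that of $C_i$. Hence the composite of the two maps is injective, and so both maps are injective. Finally, by \cite[Theorem 15.1]{LLS}, every symplectic surface is symplectically isotopic, with moving transverse boundary, to an algebraic curve in the round disk. So the second map is surjective.
\end{proof}

\begin{remark}
If the two curves are defined by polynomials, truncating the Taylor series of $F_t$ gives a complex isotopy through polynomials of bounded degree. The proof gives no estimate for that degree. It also leaves open whether the inclusion of complex curves into symplectic surfaces is a weak homotopy equivalence.
\end{remark}

\subsection{Proof of Corollary \ref{cor}}

The Milnor fiber of a germ $f$ is the complex curve $\{f(rz,rw)=\e\}\cap D^4$, where $0<\e\ll r\ll1$. Attach to the given curve $C$ the trace of a slow transverse isotopy, as in Step 1 of the appendix, and shrink the result back into $D^4$. This is a symplectic isotopy from $C$ to a surface with the same boundary as the Milnor fiber. By \cite[Theorem 17.1]{LLS}, a transverse algebraic link bounds exactly one embedded symplectic surface up to symplectic isotopy relative to the boundary. Theorem~\ref{main} gives the first assertion.

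If $\del C$ is an unknot, then $C$ is connected and the self-linking number of $\del C$ is $-\chi(C)\ge-1$. By Bennequin's inequality \cite{Be} it equals $-1$. Transverse unknots are classified by this number \cite{El}, so $\del C$ is transversely isotopic to the link of the germ $f=w$. \qed

\appendix
\section{From symplectic isotopies to Hurwitz moves}

\begin{proposition}\label{invariance}
Let $(C_{P_0},\gamma_0)$ and $(C_{P_1},\gamma_1)$ be braided representatives of fillings of $K$. Suppose that a symplectic isotopy $S_t$ joins the two curves and has boundary path homotopic to $\gamma_0\gamma_1^{-1}$. Then the two factorizations of $[K]$ are Hurwitz equivalent.
\end{proposition}

\begin{proof}
Write $K_t$ for the braid isotopy $\gamma_0\gamma_1^{-1}$. After scaling, we may assume that all $K_t$ are $C^1$-close to the circle $w=0$. We may also assume that the two curves are nearly horizontal near their boundaries.

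\emph{Step 1: conical ends.}
Identify $\C^2\setminus\{0\}$ with $\R\times S^3$ so that $\omega_{st}$ is a constant multiple of $d(e^\rho\alpha)$. Let $L_u$ be a path of parametrized transverse links. The trace $\bigcup_\rho\{\rho\}\times L_{\lambda(\rho)}$ is symplectic exactly when
\[
\alpha(L')+\lambda'\,d\alpha(\del_uL,L')>0 .
\]
This condition is affine in $\lambda'$ and holds for small $|\lambda'|$. Near its boundary, $S_t$ is such a trace with $\lambda'=1$. Decreasing $\lambda'$ to $0$ extends it by a cone; compare \cite[Appendix A]{Ob}. Then insert, slowly, the homotopy from $\del S_t$ to $K_t$. We obtain symplectic surfaces $\widehat S_t\subset\C^2$ which agree with the cones over $K_t$ outside a ball of radius less than some $R$.

For $t=0,1$ no homotopy is inserted, and the added part is nearly horizontal. So $z|_{\widehat S_t}$ is a branched covering with the braid monodromy of $P_t$.

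\emph{Step 2: almost complex structures.}
Embed a large bidisk containing all the sets $\widehat S_t\cap\{|z|\le R+1\}$ in $S^2\times S^2$, where the factors have equal areas. Choose tame almost complex structures $J_t$ such that:
\begin{itemize}
\item $J_t$ is standard near $S^2\times\{\infty\}$;
\item $\widehat S_t\cap\{|z|\le R+1\}$ is $J_t$-holomorphic;
\item the projection $z$ is $J_t$-holomorphic on $\{|z|\ge R\}$, and everywhere if $t=0,1$.
\end{itemize}
Where the last two conditions overlap, the surface is complex or nearly horizontal. There we use $i$ on the vertical plane and the lift of $i$ on the tangent plane, which gives a structure close to the standard one. The choice extends because the tame structures preserving a symplectic plane form a contractible space.

By Gromov's theorem (\cite{Gr}, see also \cite[Section 9.4]{MS}), the $J_t$-spheres in the class $[\mathrm{pt}\times S^2]$ are the fibers of a smooth fibration which depends smoothly on $t$. Each fiber meets $S^2\times\{\infty\}$ once and transversely. This defines a projection $\pi_t$ to $S^2$. It equals $z$ over $\{|z|\ge R\}$, and everywhere if $t=0,1$.

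\emph{Step 3: monodromy.}
Perturb $J_t$, for $0<t<1$, in the part of $\{|z|<R\}$ away from $\widehat S_t$ and from $S^2\times\{\infty\}$. Every fiber tangent to $\widehat S_t$ passes through this region. Any section of its normal bundle which solves the linearized equation outside the region is induced by such a perturbation. These sections have arbitrary values and complex derivatives at finitely many given points. To see this, allow a pole of high order inside the region, and use that a real Cauchy--Riemann operator on a line bundle of degree at least $-1$ over $S^2$ is surjective.

Thus the fibers with two tangencies, or with one of higher order, are cut out transversely. They have codimension four in a three-dimensional family, so generically they do not occur. The critical values of $\pi_t|_{\widehat S_t}$ then move as distinct points in $\{|z|<R\}$, each with a positive half-twist as its monodromy.

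Carry along a geometric basis based at $z=R$. The monodromies are constant once the configurations in the fiber over $R$ are identified by their motion. Up to positive radial rescaling, that motion is $K_t(0)$. Hence the two factorizations differ only by a change of geometric basis.
\end{proof}

\begin{remark}
Pseudoholomorphic pencils were used in this way by Boileau and Orevkov \cite{BO} and by Kharlamov and Kulikov \cite{KK}. Proposition~\ref{invariance} is a version of \cite[Theorem 13.1(ii)]{LLS}, which treats surfaces with a fixed conical end. The proof is included to obtain the form needed for thin curves with moving boundary.
\end{remark}

\end{document}
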